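# Regularity for quadratic variational problems without conformal invariance or monotonicity

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that in two dimensions every finite-energy critical point of a smooth elliptic quadratic functional, with values in any closed manifold, is smooth. This removes conformal invariance from the theorems of Hélein and Rivière. It covers Oseen–Frank and Cosserat energies with arbitrary positive elastic constants. In three dimensions we prove, without a monotonicity formula, that stationary points of every positive definite quadratic Cosserat energy are smooth outside a closed set of zero length. For the Gastel–Neff system we prove partial regularity of stationary solutions in every dimension.

## 1. Introduction

Let $\Omega\subset\mathbb R^n$ be bounded and open. Let $N=\mathbb R^k\times M\subset\mathbb R^d$, where $M$ is a smooth compact submanifold of $\mathbb R^{d-k}$ without boundary. Either factor may be a point. For $u\in W^{1,2}(\Omega,N)$ consider
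$$
\mathcal E(u)=\int_\Omega W(x,u,\nabla u)\,dx,\qquad W(x,y,X)=\tfrac12\langle A(x,y)X,X\rangle+\langle b(x,y),X\rangle+b_0(x,y).
$$
Here $A(x,y)$ is a symmetric linear map on $\mathbb R^{d\times n}$. The coefficients are smooth and bounded together with all their derivatives. We use either the Legendre–Hadamard condition or positive definiteness. For some $\lambda>0$ and all $x\in\Omega$, $y\in N$, these read:

* **(LH)** $\langle A(z\otimes\xi),z\otimes\xi\rangle\ge\lambda|z|^2|\xi|^2$ for $z\in T_yN$ and $\xi\in\mathbb R^n$.
* **(PD)** $\langle AX,X\rangle\ge\lambda|X|^2$ whenever the columns of $X$ lie in $T_yN$.

Let $\pi$ be the nearest point projection onto $N$. We call $u$ a *weak solution* if $\frac{d}{dt}\big|_{0}\mathcal E(\pi(u+t\varphi))=0$ for all $\varphi\in C_c^\infty(\Omega,\mathbb R^d)$. A weak solution is *stationary* if also $\frac d{dt}\big|_0\mathcal E(u\circ(\mathrm{id}+tV))=0$ for all $V\in C_c^\infty(\Omega,\mathbb R^n)$.

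Our motivating examples are the Cosserat energies
$$
W=q(x,R^T\nabla m,R^T\nabla R),\qquad u=(m,R)\in\mathbb R^k\times SO(k),\tag{1.1}
$$
and their special case with one curvature constant,
$$
W=|\nabla R|^2+q(R^T\nabla m).\tag{1.2}
$$
In both, $q$ is a polynomial of degree two in the strains, with uniformly positive definite leading part. The Gastel–Neff system is the Euler–Lagrange system of an energy (1.2).

### Previous results

*Dimension two.* Hélein [19] proved that weakly harmonic maps are smooth. Rivière [24] proved regularity for all conformally invariant Lagrangians, settling Hildebrandt's conjecture. The main tool in [24] is a conservation law for systems whose principal part is the Laplacian and whose potential is antisymmetric.

Later extensions, such as [8, 10], also assume special algebraic or divergence structure. General systems with quadratic growth have discontinuous solutions [2, 13]. Gastel and Neff [15] proved smoothness for their shell energy of type (1.2). The shell model they describe has three curvature constants, and their theorem treats the one-constant case.

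*Higher dimensions.* Weak solutions can be discontinuous everywhere [23]. Minimizers of anisotropic energies are partially regular [14, 18, 22]. For stationary harmonic maps the singular set is $\mathcal H^{n-2}$-null [3, 11, 25], and the proofs rely on the monotonicity formula.

Li and Wang [21] obtained this bound for (1.2) with $n=3$ and $q(Z)=|Z-I|^2$. At the end of their introduction they ask about unequal elastic constants, for which no monotonicity formula is known. Gastel and Neff also ask for a partial regularity theory in higher dimensions; see Question B in [17].

Guo, Liu and Xiang [17] proved smoothness for the Gastel–Neff system when $\nabla u$ is small in the Morrey space $M^{2,n-2}$. That hypothesis concerns all points and all scales, so by itself it does not bound the singular set.

### New results

**Theorem 1.** *Let $n=2$ and assume (LH). Then every weak solution is smooth in $\Omega$.*

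No invariance, symmetry, stationarity or smallness of the anisotropy is assumed. For smooth data, Theorem 1 contains the theorems of Hélein and Rivière, since $\frac12|\nabla u|^2+u^*\omega$ satisfies (LH) for every two-form $\omega$. It also covers all shell energies (1.1), and the planar Oseen–Frank energy
$$
k_1(\operatorname{div}u)^2+k_2(u\cdot\operatorname{curl}u)^2+k_3|u\times\operatorname{curl}u|^2,\qquad u:\Omega\to S^2,
$$
for all $k_1,k_2,k_3>0$. Section 7 shows that "quadratic" cannot be weakened to "uniformly convex with quadratic growth".

In dimension three we need a transitive family of symmetries of the target.

* **(S)** There is $\Lambda$ with the following property. For each $y_0\in N$ and each unit vector $z\in T_{y_0}N$, there is a smooth $\Lambda$-Lipschitz tangent field $Z:N\to\mathbb R^d$ with $Z(y_0)=z$ whose flow preserves $\langle A(x,y)X,X\rangle$ for tangent $X$.

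Every energy (1.1) satisfies (PD) and (S). For (S), use the infinitesimal rigid motions $Z(m,R)=(a+\Xi(m-m_0),\Xi R)$ with $\Xi\in\mathfrak{so}(k)$.

**Theorem 2.** *Let $n=3$ and assume (PD) and (S). Then every stationary solution is smooth outside a relatively closed set of $\mathcal H^1$-measure zero. In particular, this holds for every energy (1.1).*

**Theorem 3.** *Let $n\ge3$. Every stationary solution for an energy (1.2) is smooth outside a relatively closed set of $\mathcal H^{n-2}$-measure zero.*

Theorem 2 answers the question of Li and Wang on stationary solutions for curvature exponent $2$ and no external loads. It also allows anisotropic curvature energies. Theorem 3 gives partial regularity for stationary solutions of the Gastel–Neff system with no Morrey hypothesis. We do not know whether (S) can be removed from Theorem 2. In particular, the three-dimensional Oseen–Frank energy with unequal constants is not covered.

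### Method

In the plane, $A$ determines an effective Riemannian metric on the target. It is the prelogarithmic energy factor of anisotropic elasticity; compare [1]. We use its Levi-Civita connection to build a gauge, and we prove that the gauge is bounded by averaging over the angle around each point. This yields a conservation law of Rivière's type.

In dimension three, the scaled energy of a ball is controlled by a one-dimensional maximal function of the energy on slices. This rules out concentration on most slices. Stationarity then controls the energy between those slices.

Lack of monotonicity is also the central difficulty for anisotropic varifolds, where there has been recent progress [9, 12]. We do not use those results.

## 2. Preliminaries

Constants $C$ depend only on $n$, $N$ and the bounds on the data. We write $h_E$ for the mean of $h$ on $E$, and $tB$ for the concentric dilate of a ball $B$. All balls are compactly contained in $\Omega$. Put
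$$
[h]_{q,E}=\Big(\frac1{|E|}\int_E|h|^q\Big)^{1/q},\qquad F=(1+|\nabla u|^2)^{1/2},\qquad \Theta(B_r)=r[F]_{2,B_r}\ge r .
$$

**Removing the constraint.** For $y$ near $N$, replace $W$ by
$$
W(x,\pi(y),D\pi(y)X)+\tfrac12|X-D\pi(y)X|^2 .
$$
At $y\in N$ this integrand satisfies (LH), respectively (PD), for all $z$, respectively all $X$. The same is then true in a uniform neighbourhood of $N$, with a smaller $\lambda$. Interpolating with $\frac12|X|^2$ by a cutoff in $y$ gives an integrand with the same properties for all $y\in\mathbb R^d$.

The energy of $N$-valued maps is unchanged. The new energy of $u+t\varphi$ is $\mathcal E(\pi(u+t\varphi))+O(t^2)$. Keeping the notation $W,A$ for the extension, we find that a weak solution satisfies
$$
\operatorname{div}(A\nabla u)^j=\tfrac12\langle(\partial_{y_j}A)\nabla u,\nabla u\rangle+f^j,\qquad |f|\le CF,\tag{2.1}
$$
where $A=A(x,u)$. By approximation, bounded compactly supported $W^{1,2}$ functions are admissible test functions. We write $\partial_v$ for the derivative in the variable $y$ along $v\in\mathbb R^d$.

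A stationary solution also satisfies, for compactly supported Lipschitz fields $V$,
$$
\int W\operatorname{div}V-\langle W_X,\nabla u\,\nabla V\rangle+W_x\cdot V=0.\tag{2.2}
$$

We use three classical facts.

**(a) Terpstra's theorem** ([26], [7, §5.3]). A quadratic form on $\mathbb R^{d\times2}$ that is nonnegative on rank-one matrices is the sum of a nonnegative form and a linear combination of $2\times2$ minors.

Apply this to $A-\lambda I$, and use a partition of unity on the compact set of admissible tensors. For $n=2$ we obtain
$$
A=A^++L,\qquad A^+\ge\tfrac\lambda2 I,\tag{2.3}
$$
where $\langle LX,X\rangle$ is a combination of minors. Both $A^+$ and $L$ are smooth in $(x,y)$ and bounded together with their derivatives.

**(b) Wente's inequality** (see [5]). On a disc $D$, for $a\in W^{1,2}\cap L^\infty$ and $v_1,v_2\in W_0^{1,2}$,
$$
\Big|\int_D a\,dv_1\wedge dv_2\Big|\le C\|\nabla a\|_2\|\nabla v_1\|_2\|\nabla v_2\|_2 .
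$$

**(c) Higher regularity** [16, Ch. VI]. Let $u\in W^{1,2}$ be a Hölder continuous solution of $\operatorname{div}(a(x,u)\nabla u)=h$, where $a$ is smooth and positive definite and $|h|\le CF^2$. Then $u\in C^{1,\alpha}_{\rm loc}$.

By Schauder theory, Hölder continuous solutions of (2.1) are therefore smooth. When $n=2$, we first move $\operatorname{div}(L\nabla u)$ to the right-hand side. This term contains no second derivatives and is $O(F^2)$.

## 3. A conservation law in the plane

In this section $n=2$.

### 3.1. The effective metric

Fix $(x,y)$. Let $\nu=(\cos\theta,\sin\theta)$ and $\tau=(-\sin\theta,\cos\theta)$. A bar denotes the mean over $\theta$, with all other variables fixed.

For $\xi,\eta\in\mathbb R^2$ define a $d\times d$ matrix by $A_{\xi\eta}z=(A(z\otimes\eta))\xi$. By (LH), $A_{\tau\tau}\ge\lambda I$. Put
$$
H=\overline{A_{\tau\tau}^{-1}},\qquad \kappa=H^{-1}\overline{A_{\tau\tau}^{-1}A_{\tau\nu}},\qquad T=A_{\tau\tau}^{-1}(\kappa-A_{\tau\nu}),\qquad Ez=z\otimes\nu+Tz\otimes\tau .
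$$
Then $\kappa$ is independent of $\theta$, and
$$
\overline T=0,\qquad (AEz)\tau=\kappa z.\tag{3.1}
$$
Thus $Ez/r$ is the gradient of a solution of the frozen system on $\mathbb R^2\setminus\{0\}$ that grows like $z\log r$.

Define the symmetric form
$$
g(z,z')=\overline{\langle AEz,Ez'\rangle}.
$$
The minors of $Ez$ have mean zero because $\overline T=0$. Hence $g\ge\frac\lambda2I$ by (2.3).

If $a(\theta)\in\mathbb R^d$ has mean zero, then (3.1) gives
$$
\overline{\langle AEz,\ z'\otimes\nu+a\otimes\tau\rangle}=\overline{(AEz)\nu}\cdot z'=g(z,z').\tag{3.2}
$$
The last equality is the case $a=Tz'$. Now $(\partial_vE)z=(\partial_vT)z\otimes\tau$ and $\overline{\partial_vT}=0$. So (3.2) implies
$$
(\partial_vg)(z,z')=\overline{\langle(\partial_vA)Ez,Ez'\rangle}.\tag{3.3}
$$

Identify $g$ with a matrix. For $v\in\mathbb R^d$ define
$$
K_vz=\tfrac12g^{-1}(\partial_zg)v,\qquad \Gamma_vX=\tfrac12(\partial_vA)X+A(K_vX)-K_v^T(AX).
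$$
The last two terms form an antisymmetric operator, so
$$
\langle\Gamma_vX,X\rangle=\tfrac12\langle(\partial_vA)X,X\rangle.\tag{3.4}
$$
By (3.2) and (3.3),
$$
\begin{aligned}
\gamma(v,a,z):=\overline{\langle\Gamma_vEa,Ez\rangle}
&=\tfrac12(\partial_vg)(a,z)+g(K_va,z)-g(a,K_vz)\\
&=\tfrac12\big[(\partial_vg)(a,z)+(\partial_ag)(v,z)-(\partial_zg)(v,a)\big].
\end{aligned}
$$
These are the Christoffel symbols of $g$. In particular,
$$
\gamma(v,a,z)+\gamma(z,a,v)=(\partial_ag)(v,z).\tag{3.5}
$$

### 3.2. The gauge

**Proposition 4.** *Let $u$ solve (2.1) on a disc $D$, and let $\varepsilon=\|F\|_{L^2(D)}$ be sufficiently small. Then there is $P\in W^{1,2}(D,GL(d))$ with*
$$
\|P\|_\infty+\|P^{-1}\|_\infty\le C,\qquad\|\nabla P\|_2\le C\varepsilon,
$$
*such that $J_i=A\nabla P_i+\Gamma_{P_i}\nabla u$ is divergence free for each column $P_i$ of $P$. For every constant $y_0\in\mathbb R^d$,*
$$
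\operatorname{div}\big((A\nabla u)^TP_i-J_i^T(u-y_0)\big)=f\cdot P_i.\tag{3.6}
$$

*Proof.* **Step 1: a truncated problem.** By (2.3) and Wente's inequality,
$$
\int_D\langle A\nabla v,\nabla v\rangle\ge(\tfrac\lambda2-C\varepsilon)\|\nabla v\|_2^2\qquad\text{for }v\in W^{1,2}_0(D,\mathbb R^d).
$$
So this form is coercive for small $\varepsilon$.

Let $P^0=g(x,u)^{-1/2}$, so that $\|\nabla P^0\|_2\le C\varepsilon$. Let $\beta$ be the nearest point projection of $\mathbb R^d$ onto the ball $\{|v|^2\le3/\lambda\}$. Given $v\in L^2$, the Lax–Milgram lemma gives a unique $\tilde v\in P_i^0+W_0^{1,2}$ with
$$
\operatorname{div}(A\nabla\tilde v+\Gamma_{\beta(v)}\nabla u)=0,
$$
and $\|\nabla\tilde v\|_2\le C\varepsilon$.

The map $v\mapsto\tilde v$ is continuous on $L^2$ by dominated convergence, and its range is precompact. Schauder's theorem gives a fixed point $P_i$. Thus
$$
J_i:=A\nabla P_i+\Gamma_{\beta(P_i)}\nabla u,\qquad\operatorname{div}J_i=0,\qquad\|\nabla P\|_2+\|J\|_2\le C\varepsilon .
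$$

For $U=(x,y,P)$ put $G(U)=P^Tg(x,y)P$. Choose a smooth $\eta:\mathbb R\to[0,1]$ with $\eta=0$ on $(-\infty,\frac1{16}]$ and $\eta=1$ on $[\frac14,\infty)$. Using the Frobenius norm, set
$$
\Phi(U)=\eta(|G-I|^2),\qquad\Sigma=\{U:\tfrac14\le|G-I|\le\tfrac12\}.
$$
If $|G-I|\le\frac12$, then $\beta(P_i)=P_i$ for all $i$, and $|P|+|P^{-1}|\le C$.

From now on, functions of $U$ are evaluated at $U(x)=(x,u(x),P(x))$. Note that $\|\nabla U\|_2\le C\varepsilon$. We shall prove that $\Phi(U)\le C\varepsilon$ almost everywhere.

**Step 2: negligible terms.** The function $\Phi$ is Lipschitz and vanishes at $(x,u,P^0)$. Hence $\Phi(U)\in W_0^{1,2}(D)$. Use polar coordinates $(r,\theta)$ about $x_0\in D$. For almost every $x_0$, the function $|\nabla U|/r$ is integrable and
$$
\Phi(U(x_0))=-\frac1{2\pi}\int_D\partial_\nu[\Phi(U)]\,\frac{dx}r.\tag{3.7}
$$
Fix such a point. Write $h\simeq h'$ if
$$
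\Big|\int_D(h-h')\,\frac{dx}r\Big|\le C\varepsilon
$$
with $C$ independent of $x_0$. The radius of $D$ is at most $\varepsilon$, so $h\simeq0$ whenever $|h|\le C$.

By a *coefficient* we mean a smooth function $c(U,\theta)$ that is periodic in $\theta$, vanishes for $U\notin\Sigma$, and is bounded by $C$ together with its first derivatives. We claim that vector-valued coefficients satisfy
$$
c\cdot\partial_\nu u\simeq c\cdot\partial_\nu P_i\simeq c\cdot(A\nabla u)\tau\simeq c\cdot J_i\tau\simeq0\qquad\text{if }\bar c=0,\tag{3.8}
$$
$$
c\cdot\partial_\tau u\simeq c\cdot\partial_\tau P_i\simeq c\cdot J_i\nu\simeq0\qquad\text{if }c\text{ is independent of }\theta.\tag{3.9}
$$

Componentwise, each term in (3.8) has the form $c\,V\cdot\tau$. Here $V$ is a row of $\nabla^\perp u$, $\nabla^\perp P_i$, $A\nabla u$ or $J_i$. In each case $|V|\le C|\nabla U|$ and $\|\operatorname{div}V\|_1\le C\varepsilon^2$. For $A\nabla u$ this follows from (2.1), and the other fields are divergence free.

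Since $\bar c=0$, the primitive $\psi(U,\theta)=\int_0^\theta c(U,\theta')\,d\theta'$ is a coefficient. Moreover,
$$
\nabla[\psi(U,\theta)]=c\,\tau/r+O(|\nabla U|).
$$
Let $\zeta_\delta$ vanish on $B_\delta(x_0)$ and equal $1$ outside $B_{2\delta}(x_0)$, with $|\nabla\zeta_\delta|\le C/\delta$. Then $\zeta_\delta\psi\in W_0^{1,2}\cap L^\infty$, and we test $\operatorname{div}V$ with it. The term containing $\nabla\zeta_\delta$ is at most $C\|V\|_{L^2(B_{2\delta}(x_0))}$, which tends to zero with $\delta$. Therefore
$$
\Big|\int_Dc\,V\cdot\tau\,\frac{dx}r\Big|\le C\|\operatorname{div}V\|_1+C\|V\|_2\|\nabla U\|_2\le C\varepsilon^2 .
$$
This proves (3.8).

Componentwise, each term in (3.9) has the form $h\,\partial_\tau v$, with $h=c(U)\in W^{1,2}_0(D)$ and $\|\nabla v\|_2\le C\varepsilon$. For $J_i\nu$, take $v$ to be a stream function. Extend $h$ by zero, and extend $v$ to $\mathbb R^2$ with comparable Dirichlet norm. Subtracting the mean of $h$ on each circle and using Wirtinger's inequality, we get
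$$
\Big|\int h\,\partial_\tau v\,\frac{dx}r\Big|=\Big|\int_0^\infty\!\!\int_0^{2\pi}h\,\partial_\theta v\,d\theta\,\frac{dr}r\Big|\le\|\nabla h\|_2\|\nabla v\|_2\le C\varepsilon^2 .
$$
This proves (3.9).

**Step 3: averaging $\nabla u$.** Let $\varrho=(A\nabla u)\tau-\kappa\,\partial_\nu u$. By the definition of $T$,
$$
A_{\tau\tau}^{-1}\varrho=\partial_\tau u-T\partial_\nu u,\qquad\nabla u=E\,\partial_\nu u+(A_{\tau\tau}^{-1}\varrho)\otimes\tau .
$$
Any vector-valued coefficient can be written as $c=c_0+A_{\tau\tau}^{-1}c_1$, where $c_1=H^{-1}\bar c$ and $\overline{c_0}=0$. Then
$$
c\cdot\varrho=c_0\cdot(A\nabla u)\tau-(\kappa^Tc_0)\cdot\partial_\nu u+c_1\cdot\partial_\tau u-(T^Tc_1)\cdot\partial_\nu u\simeq0
$$
by (3.8), (3.9) and $\overline T=0$.

Hence $\langle Z,\nabla u\rangle\simeq\langle Z,E\partial_\nu u\rangle$ for every matrix-valued coefficient $Z$. Applying (3.8) once more, with $E^*$ the adjoint of $E$, gives
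$$
\langle Z,\nabla u\rangle\simeq\overline{E^*Z}\cdot\partial_\nu u.\tag{3.10}
$$

**Step 4: the gauge is parallel on average.** Let $z=z(U)$ be a vector-valued coefficient independent of $\theta$. By (3.8) and (3.9),
$$
\langle J_i,Ez\rangle=z\cdot J_i\nu+Tz\cdot J_i\tau\simeq0 .
$$
Using also (3.1) and (3.2),
$$
\langle A\nabla P_i,Ez\rangle=(AEz)\nu\cdot\partial_\nu P_i+\kappa z\cdot\partial_\tau P_i\simeq g(\partial_\nu P_i,z).
$$
On $\Sigma$ we have $\beta(P_i)=P_i$. So (3.10), with $Z=\Gamma_{P_i}^*Ez$, gives
$$
\langle\Gamma_{\beta(P_i)}\nabla u,Ez\rangle\simeq\gamma(P_i,\partial_\nu u,z).
$$
Together these yield
$$
g(\partial_\nu P_i,z)+\gamma(P_i,\partial_\nu u,z)\simeq0.\tag{3.11}
$$

The functions $\phi_{ij}=2\eta'(|G-I|^2)(G-I)_{ij}$ are coefficients, and they are symmetric in $i,j$. The chain rule and (3.5) give
$$
\partial_\nu[\Phi(U)]=2\sum_{i,j}\phi_{ij}\big[g(\partial_\nu P_i,P_j)+\gamma(P_i,\partial_\nu u,P_j)\big]+O(1).
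$$
The term $O(1)$ comes from the explicit dependence of $g$ on $x$. Taking $z=\phi_{ij}P_j$ in (3.11), we obtain $\partial_\nu[\Phi(U)]\simeq0$.

By (3.7), $\Phi(U)\le C\varepsilon<1$ almost everywhere. Hence $|G-I|<\frac12$ almost everywhere. This proves the bounds on $P$ and $P^{-1}$, and shows that $\beta(P_i)=P_i$.

**Step 5: the conservation law.** Test (2.1) with $\varphi P_i$, where $\varphi\in C_c^\infty(D)$. By (3.4),
$$
\operatorname{div}((A\nabla u)^TP_i)=\langle J_i,\nabla u\rangle+f\cdot P_i .
$$
Since $\operatorname{div}J_i=0$, this is (3.6). ∎

## 4. Comparison with constant coefficients

Now let $n\ge2$. We compare $u$ with solutions of linear systems in an exponent below $2$, in the spirit of Chang, Wang and Yang [4].

**Lemma 5.** *Let $A_0$ be a constant Legendre–Hadamard tensor and let $1<s<2$. Suppose that $v\in W^{1,2}(B)$ solves $\operatorname{div}(A_0\nabla v)=\operatorname{div}Y+h$ in $B=B_r$. Put $\delta=[Y]_{s,B}+r[h]_{s,B}$. Then for $0<t\le\frac12$,*
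$$
[\nabla v]_{s,tB}\le C\big([\nabla v]_{1,B}+t^{-n}\delta\big),\qquad[\nabla v-(\nabla v)_{tB}]_{1,tB}\le C\big(t[\nabla v]_{1,B}+t^{-n}\delta\big).
$$

*Proof.* Extend $Y$ and $h$ by zero and convolve the right-hand side with the fundamental solution. By the Calderón–Zygmund estimate, this gives a solution $v_1$ with $[\nabla v_1]_{s,B}\le C\delta$. The function $v_2=v-v_1$ solves the homogeneous system, so
$$
\sup_{B/2}\big(|\nabla v_2|+r|\nabla^2v_2|\big)\le C[\nabla v_2]_{1,B}.
$$
Both inequalities follow. ∎

Fix $p\in(\frac{2n}{n+2},2)$, so that $p^*=\frac{np}{n-p}>2$. Fix $s\in(1,p)$ with $\frac1s\ge\frac12+\frac1{p^*}$.

Call a ball $B=B_r$ **$\sigma$-good** if, for some value $A_0=A(x',y')$,
$$
\operatorname{div}(A_0\nabla u)=\operatorname{div}Y+h\ \text{ in }B,\qquad[Y]_{s,B}+r[h]_{s,B}\le\sigma[F]_{p,B}.
$$

**Lemma 6.** *Let $u$ be a weak solution and assume (LH).*

1. *If $n=2$ and $\Theta(B)$ is small, then every ball $B'\subset B$ is $C\Theta(B)$-good.*
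2. *If (S) holds, then every ball $B$ of radius at most $1$ is $C\Theta(B)$-good.*

*Proof.* (1) Apply Proposition 4 on $B$, and put $\mathcal A=P^TA$. Let $B'$ have radius $\rho$. By (3.6),
$$
\operatorname{div}(\mathcal A\nabla u)=\operatorname{div}Y_1+P^Tf,\qquad|Y_1|\le|J||u-u_{B'}|.
$$
The Hölder and Sobolev–Poincaré inequalities give
$$
[Y_1]_{s,B'}\le C\rho[J]_{2,B'}[F]_{p,B'}\le C\Theta(B)[F]_{p,B'} .
$$
The same bound holds for $\rho[P^Tf]_{s,B'}$, since $\rho\le\Theta(B)$.

Let $\frac1q=\frac1s-\frac1p$. By the Sobolev–Poincaré inequality and averaging, there is $x'\in B'$ with $|P(x')^{-1}|\le C$ and
$$
[\mathcal A-\mathcal A(x')]_{q,B'}\le C\|\nabla\mathcal A\|_{L^2(B')}\le C\Theta(B).
$$
So $(\mathcal A(x')-\mathcal A)\nabla u$ obeys the same bound as $Y_1$. Add its divergence to both sides of the equation and multiply by $P(x')^{-T}$. This proves (1).

(2) Let $B=B_r$. Choose a value $y_0\in N$ of $u$ with $[u-y_0]_{p^*,B}\le Cr[F]_{p,B}$. Let $A_0$ be the value of $A$ at the centre of $B$ and $y_0$.

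For a unit vector $z\in T_{y_0}N$, take $Z$ from (S). Invariance says that
$$
\langle AX,DZ\,X\rangle+\tfrac12\langle(\partial_ZA)X,X\rangle=0
$$
for tangent $X$. Testing (2.1) with $\varphi Z(u)$ therefore gives Noether's identity
$$
\operatorname{div}\big((A\nabla u)^TZ(u)\big)=f\cdot Z(u).
$$
If $Z$ is unbounded, first insert a cutoff $\chi(|u|/j)$. The extra term is $O(\int_{\{|u|\ge j\}}|\nabla u|^2)$, which tends to zero as $j\to\infty$.

Next,
$$
|(A_0\nabla u)^Tz-(A\nabla u)^TZ(u)|\le C(r+|u-y_0|)F .
$$
For a unit vector $z\perp T_{y_0}N$, our extension of $A$ gives $(A_0\nabla u)^Tz=(\nabla u)^Tz$. This is at most $C|u-y_0|F$ in size, because $\nabla u$ is tangent to $N$ at $u$.

Hence $\operatorname{div}(A_0\nabla u)=\operatorname{div}Y+h$ with $|Y|+r|h|\le C(r+|u-y_0|)F$. By Hölder's inequality,
$$
[Y]_{s,B}+r[h]_{s,B}\le Cr[F]_{p,B}[F]_{2,B}=C\Theta(B)[F]_{p,B}.
$$
This proves (2). ∎

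## 5. A reverse Hölder inequality

Let $B=B_r(0)$, $\ell=r/(10\sqrt n)$ and $Q=(-\ell,\ell)^n$. Let $\mathcal M$ be the uncentred Hardy–Littlewood maximal operator. For a weight $w$, write $w(E)=\int_Ew$.

**Lemma 7.** *Let $0<w\le1$ almost everywhere on $Q$, and assume the following.*

1. *$w(S)\le104\,w(E)$ for each dyadic subcube $S$ of $Q$ and each $E\subset S$ with $|E|\ge|S|/2$.*
2. *Each ball $B'\subset\frac12B$ is $\sigma w(x)^{-1/2}$-good for almost every $x\in B'\cap Q$.*

*Then for $0<t\le\frac12$,*
$$
\frac1{|Q|}\int_QF^2w\le C(t+t^{-n}\sigma)^2[F]_{2,B}^2+Ct^{-2n}[F]_{1,B}^2 .
$$

*Proof.* Put $\omega(S)=[\nabla u-(\nabla u)_S]_{1,S}$. Let $\omega^*(x)$ be the supremum of $\omega(S)$ over the dyadic subcubes of $Q$ containing $x$. We first prove the weighted Fefferman–Stein inequality
$$
\|\nabla u-(\nabla u)_Q\|_{L^2(w)}\le C\|\omega^*\|_{L^2(w)}\tag{5.1}
$$
by the usual stopping argument; compare [20].

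Select $Q$. Inside each selected cube $S$, select the maximal dyadic cubes $S'$ with $[\nabla u-(\nabla u)_S]_{1,S'}>2\omega(S)$. They occupy at most half of $S$, and they satisfy
$$
|(\nabla u)_{S'}-(\nabla u)_S|\le2^{n+1}\omega(S).
$$
On the remaining set $E_S\subset S$ we have $|\nabla u-(\nabla u)_S|\le2\omega(S)$. Telescoping gives, almost everywhere,
$$
|\nabla u-(\nabla u)_Q|\le C\sum_{S\text{ selected}}\omega(S)1_S .
$$

Let $\mathcal M_w$ be the dyadic maximal operator for the measure $w\,dx$. Its norm on $L^2(w)$ is at most $2$. The sets $E_S$ are disjoint. So for $h\ge0$, assumption 1 gives
$$
\int_Q|\nabla u-(\nabla u)_Q|\,hw\le C\sum_S\omega(S)\,w(E_S)\inf_S\mathcal M_wh\le C\int_Q\omega^*\,(\mathcal M_wh)\,w .
$$
Duality proves (5.1).

If $S$ has side $\ell_S>t\ell$, then $\omega(S)\le Ct^{-n}[F]_{1,B}$. Otherwise, the concentric ball $B'$ of radius $\sqrt n\,\ell_S/t$ lies in $\frac12B$. Also $tB'$ contains $S$ and has comparable volume. Lemma 5 and assumption 2, applied to these balls, yield
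$$
\omega^*\le C\big(t+t^{-n}\sigma w^{-1/2}\big)\big(\mathcal M(F^p1_B)\big)^{1/p}+Ct^{-n}[F]_{1,B}.
$$
Insert this in (5.1). The lemma follows because $w\le1$ and $\mathcal M$ is bounded on $L^{2/p}$. ∎

For Theorem 3 we need one more lemma.

**Lemma 8.** *In the setting of Theorem 3, if $\Theta(B)$ is small, then $\Theta(B')\le C\Theta(B)$ for all balls $B'\subset\frac12B$.*

*Proof.* Move a given point of $\frac12B$ to the origin. Let $F_m=(1+|\nabla m|^2)^{1/2}$. For $\rho\le\rho_0:=r/2$ put
$$
e_m(\rho)=\rho^{2-n}\int_{B_\rho}F_m^2,\qquad e_R(\rho)=\rho^{2-n}\int_{B_\rho}|\nabla R|^2 .
$$

*Decay of $e_m$.* The equation for $m$ has the form $\operatorname{div}(a(R)\nabla m+a_1(R))=0$, with $a$ uniformly positive definite. Let $s_0=\frac{2n}{n+2}>1$ and $t\le\frac14$. The Caccioppoli and Sobolev–Poincaré inequalities give
$$
[F_m]_{2,B_{t\rho}}\le C[F_m]_{s_0,B_{2t\rho}} .
$$
Choose $R_0\in SO(k)$ with $[R-R_0]^2_{2,B_\rho}\le Ce_R(\rho)$. Then $\operatorname{div}(a(R_0)\nabla m)=\operatorname{div}Y$ with $|Y|\le C|R-R_0|F_m$. Since $R$ is bounded,
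$$
[Y]_{s_0,B_\rho}\le C[R-R_0]_{n,B_\rho}[F_m]_{2,B_\rho}\le Ce_R(\rho)^{1/n}[F_m]_{2,B_\rho}.
$$
Lemma 5 now gives
$$
e_m(t\rho)\le C_1t^2\big(1+t^{-n}e_R(\rho)^{1/n}\big)^2e_m(\rho).
$$
Fix $t$ with $4C_1t^2\le\frac12$. Then
$$
e_R(\rho)\le t^{n^2}\quad\Longrightarrow\quad e_m(t\rho)\le\tfrac12e_m(\rho).\tag{5.2}
$$

*Growth of $e_R$.* Let $\chi$ be smooth and nonincreasing, equal to $1$ on $[0,\frac12]$ and supported in $[0,1)$. Put
$$
\tilde e(\rho)=\rho^{2-n}\int\chi(|x|/\rho)|\nabla R|^2 .
$$
Use $V=\chi(|x|/\rho)x$ in (2.2), with the original integrand (1.2), and multiply by $\rho^{2-n}$. The term $q(R^T\nabla m)$ contributes $O(e_m(\rho))$. The term $|\nabla R|^2$ contributes
$$
-\rho\tilde e'(\rho)-2\rho^{2-n}\int\frac{|x|}\rho\,\chi'\Big(\frac{|x|}\rho\Big)\,|\partial_{|x|}R|^2 .
$$
Hence $\rho\tilde e'(\rho)\ge-Ce_m(\rho)$. Integrating,
$$
e_R(\rho)\le Ce_R(\rho_0)+C\int_\rho^{\rho_0}e_m(\rho')\,\frac{d\rho'}{\rho'}.\tag{5.3}
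$$

*Induction.* Suppose that $e_m(t^i\rho_0)\le2^{-i}e_m(\rho_0)$ for $i\le j$. Then $e_m\le C2^{-i}\Theta(B)^2$ on $[t^{i+1}\rho_0,t^i\rho_0]$ for these $i$. By (5.3), $e_R\le C\Theta(B)^2$ on $[t^{j+1}\rho_0,\rho_0]$, with $C$ independent of $j$. If $\Theta(B)$ is small, (5.2) gives the hypothesis for $j+1$. Thus $e_m+e_R\le C\Theta(B)^2$ on $(0,\rho_0]$. ∎

**Proposition 9.** *Let $a=1/(20\sqrt n)$. In the setting of each of Theorems 1–3 there is $\varepsilon_1>0$ such that*
$$
\Theta(B)\le\varepsilon_1\quad\Longrightarrow\quad[F]_{2,aB}\le\tfrac12[F]_{2,B}+C[F]_{1,B}.
$$

*Proof.* It suffices to prove, for small $\Theta(B)$ and all $0<t\le\frac12$, that
$$
[F]_{2,Q/2}^2\le C(t+t^{-n}\Theta(B))^2[F]_{2,B}^2+Ct^{-2n}[F]_{1,B}^2.\tag{5.4}
$$
Indeed $aB\subset Q/2$, and we can choose first $t$ and then $\varepsilon_1$ small.

For Theorems 1 and 3, Lemmas 6 and 8 show that every ball in $\frac12B$ is $C\Theta(B)$-good. Lemma 7 with $w=1$ gives (5.4).

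Now consider Theorem 2, so $n=3$. For $i=1,2,3$ and $\xi\in\mathbb R$, define
$$
e_i(\xi)=\int_{B\cap\{x_i=\xi\}}F^2\,d\mathcal H^2,\qquad\bar e=\frac1{2r}\int_BF^2,\qquad w_i(x)=\frac{\bar e}{\mathcal Me_i(x_i)} .
$$
Then $0<w_i\le1$ almost everywhere on $Q$. This is a weight of Coifman–Rochberg type [6]. We check the two assumptions of Lemma 7.

*Assumption 1.* For an interval $I$, let $\mu=\inf_I\mathcal Me_i$. An interval that meets both $I$ and the complement of $3I$ has length at least $|I|$. Hence
$$
\mathcal M(e_i1_{\mathbb R\setminus3I})\le2\mu\quad\text{on }I.
$$
Also $\int_{3I}e_i\le3|I|\mu$. The weak $(1,1)$ inequality, with constant $2$, gives
$$
|\{\mathcal M(e_i1_{3I})>24\mu\}|\le|I|/4 .
$$
So $w_i\le\bar e/\mu$ on $I$, while $w_i\ge\bar e/(26\mu)$ on at least three quarters of $I$. Assumption 1 follows.

*Assumption 2.* Let $B'\subset B$ have radius $\rho$ and contain $x$. Because $n=3$,
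$$
\Theta(B')^2=\frac C\rho\int_{B'}F^2\le C\,\mathcal Me_i(x_i)\le\frac{C\,\Theta(B)^2}{w_i(x)} .
$$
By Lemma 6(2), assumption 2 holds with $\sigma=C\Theta(B)$.

*Removing the weight.* By the weak $(1,1)$ inequality, $w_i\ge1/C$ on at least half of each of the intervals $\pm[\ell/2,\ell]$. Taking normalized primitives of $w_i$ on these intervals, we obtain Lipschitz functions $\zeta_i:\mathbb R\to[0,1]$ with
$$
\zeta_i=1\text{ on }[-\tfrac\ell2,\tfrac\ell2],\qquad\zeta_i=0\text{ outside }[-\ell,\ell],\qquad|\zeta_i'|\le Cw_i/r .
$$
Use $V=\zeta x$ in (2.2), where $\zeta=\prod_i\zeta_i(x_i)$. The factor multiplying $\zeta$ is
$$
3W-\langle W_X,\nabla u\rangle+W_x\cdot x=\tfrac12\langle A\nabla u,\nabla u\rangle+O(F+rF^2)\ge\tfrac\lambda4F^2-C .
$$
Here we used (PD) and the smallness of $r\le\Theta(B)$. The other terms are $O(r|\nabla\zeta|F^2)$. Therefore
$$
\int_{Q/2}F^2\le C|Q|+C\sum_{i=1}^3\int_QF^2w_i .
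$$
Since $[F]_{1,B}\ge1$, Lemma 7 gives (5.4). ∎

## 6. Proof of Theorems 1–3

We show that there is $\varepsilon_0>0$ such that
$$
\Theta(B)\le\varepsilon_0\quad\Longrightarrow\quad u\in C^\infty(\tfrac12B).\tag{6.1}
$$

Let $j\ge1$ and $t=a^j$. Suppose that $\Theta(B)\le\delta_j$, where $\delta_j$ is small depending on $j$. Then $\Theta(a^iB)\le\varepsilon_1$ for $0\le i\le j$. By Lemmas 5 and 6, for these $i$,
$$
[F]_{1,a^iB}\le C(1+t^{-n}\Theta(B))[F]_{2,B}\le2C[F]_{2,B}.
$$
Applying Proposition 9 $j$ times gives $[F]_{2,tB}\le C_*[F]_{2,B}$, with $C_*$ independent of $j$.

Fix $j$ so large that $C_*t^{1/2}\le1$. Then
$$
\Theta(B)\le\delta_j\quad\Longrightarrow\quad\Theta(tB)\le t^{1/2}\Theta(B).
$$
If $\Theta(B_r)\le\varepsilon_0$ with $\varepsilon_0$ small, we can iterate this from each ball $B_{r/2}(x)$ with $x\in B_{r/2}$. We obtain
$$
\Theta(B_\rho(x))\le C(\rho/r)^{1/2}\Theta(B_r)\qquad\text{for }\rho\le r/2 .
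$$
By Morrey's Dirichlet growth theorem, $u$ is locally Hölder continuous in $B_{r/2}$. Fact (c) of Section 2 now gives (6.1).

The singular set is relatively closed by definition. By (6.1) it is contained in
$$
\Big\{x:\ \limsup_{r\to0}\ r^{2-n}\int_{B_r(x)}|\nabla u|^2>0\Big\}.
$$
For $n=2$ this set is empty, by absolute continuity of the integral. For $n\ge3$ it is $\mathcal H^{n-2}$-null, by the standard density theorem for integrable functions [16, Ch. IV]. This proves all three theorems. ∎

## 7. The quadratic hypothesis cannot be dropped

The following example uses the same singular function as Frehse's examples [13]. Its integrand is smooth and independent of $x$.

**Proposition 10.** *There is a smooth $W(y,X)$ on $(\mathbb R/2\pi\mathbb Z)\times\mathbb R^2$ with*
$$
\tfrac14I\le W_{XX}\le2I,\qquad|W|+|W_y|+|W_{yy}|\le C|X|^2,\qquad|W_{yX}|\le C|X|,
$$
*which has a discontinuous circle-valued $W^{1,2}$ critical point on a disc.*

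*Proof.* Near $0$, let $t=\log(1/|x|)$ and $u=\log t$. Then $u\in W^{1,2}$, $|\nabla u|=e^t/t$, and $\Delta u=-|\nabla u|^2$. This equation holds weakly across $0$, because a point has zero capacity.

For large $s$ define $\phi$ by $\phi(e^t/t)=\log t$. Then $s\phi'=1/(t-1)$, and both $s\phi'$ and $s^2\phi''$ tend to zero as $s\to\infty$. Given $\delta>0$, multiply $\phi'$ by a cutoff at a large scale and integrate. This gives a smooth $\phi$ on $[0,\infty)$ that is constant near $0$, is unchanged near infinity, and satisfies $|s\phi'|+|s^2\phi''|\le\delta$.

With $s=|X|$ and $\alpha=4(y-\phi(s))$, put
$$
W=\tfrac12s^2-\tfrac14s^2\sin\alpha-\int_0^s\rho^2\phi'(\rho)\,d\rho .
$$
Then
$$
W_s=s-\tfrac s2\sin\alpha+s^2\phi'(s)(\cos\alpha-1),\qquad W_y=-s^2\cos\alpha .
$$
The eigenvalues of $W_{XX}$ are $W_s/s$ and $W_{ss}$. Both equal $1-\frac12\sin\alpha+O(\delta)$. So the stated bounds hold for small $\delta$.

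On a small disc we have $u=\phi(|\nabla u|)$, so $\alpha=0$. There $W_X=\nabla u$ and $W_y=-|\nabla u|^2$. Hence $\operatorname{div}W_X=W_y$, while $u$ mod $2\pi$ is discontinuous at $0$. ∎
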